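# An $n^{1/6+o(1)}$-Approximation for Node-Disjoint Paths in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Node-Disjoint Paths (NDP) problem, the goal is to connect as many given pairs of vertices as possible by node-disjoint paths. The best known approximation factor for $n$-vertex planar graphs is $\tilde O(n^{9/19})$, due to Chuzhoy, Kim and Li. Even for grids, nothing better than $\tilde O(n^{1/4})$ is known. We give a randomized $n^{1/6+o(1)}$-approximation for all planar graphs, improving both bounds. For every constant $\epsilon>0$, the algorithm routes $\Omega(\mathsf{OPT}^{2/3-\epsilon}/\operatorname{poly}\log n)$ pairs, where the previous exponent was $1/19$. We also show that an $n^{o(1)}$-approximation for planar NDP would give an $n^{o(1)}$-approximation for Densest $k$-Subgraph.

## 1 Introduction

An instance of NDP consists of an undirected $n$-vertex graph $G$ and a set $\mathcal M=\{(s_1,t_1),\dots,(s_k,t_k)\}$ of *demand pairs*. The *sources* $s_i$ and *destinations* $t_i$ are called *terminals*. We wish to connect the largest possible number of pairs by node-disjoint paths, and we denote this number by $\mathsf{OPT}$. NDP-Planar is the restriction of the problem to planar graphs.

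A greedy algorithm gives an $O(\sqrt n)$-approximation [KS04]. The multicommodity flow relaxation has integrality gap $\Omega(\sqrt n)$ already on grids. Chuzhoy and Kim [CK15] got around this gap for grids, with an $\tilde O(n^{1/4})$-approximation. Chuzhoy, Kim and Li [CKL16] then obtained an $\tilde O(n^{9/19})$-approximation for NDP-Planar, and an algorithm routing $\Omega(\mathsf{OPT}^{1/19}/\operatorname{poly}\log n)$ pairs. We are not aware of later improvements to these three bounds.

**Other Related Work.** Chuzhoy, Kim and Nimavat [CKN18b] gave a $2^{O(\sqrt{\log n}\log\log n)}$-approximation for grids with all sources on the boundary. They also proved that NDP on grids is $2^{\Omega(\log^{1-\epsilon}n)}$-hard to approximate unless $\mathsf{NP}\subseteq\mathsf{RTIME}(n^{\operatorname{poly}\log n})$ [CKN18a]. Their proof goes through a graph partitioning problem, to which Chuzhoy, Dalirrooyfard, Grinberg and Tan [CDGT23] later reduced Densest $k$-Subgraph (D$k$S). That reduction produces instances of quasi-polynomial size, so it does not transfer polynomial hardness factors.

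**Our Results and Techniques.** Our algorithms are randomized, and their guarantees hold with high probability.

**Theorem 1.1.** *NDP-Planar has an efficient approximation algorithm with factor $n^{1/6}\cdot 2^{O(\sqrt{\log n\log\log n})}$.*

**Theorem 1.2.** *For every constant $\epsilon>0$, the same algorithm routes $\Omega(\mathsf{OPT}^{2/3-\epsilon}/\operatorname{poly}\log n)$ demand pairs.*

The known hardness results leave room for a factor of $n^{o(1)}$. The next theorem shows that this would require the same factor for D$k$S, where the best known bound is $O(n^{1/4+\epsilon})$ [BCC+10].

**Theorem 1.3.** *Suppose that NDP on subgraphs of grids has an efficient $\beta(n)$-approximation, with $\beta$ non-decreasing. Then D$k$S on $N$-vertex graphs has an efficient randomized $O(\beta(N^{O(1)})^2)$-approximation.*

We now outline the algorithm. We compute a random hierarchical clustering of the planar dual. It gives a spanning tree of the dual, and hence a complementary spanning tree of the primal graph. Walking around the latter tree orders the terminals. At each scale $r$, the clustering also groups the terminals into *cells*. About $r$ paths fit between the cells, so a routing of at most $r$ pairs may reorder the cells at will. We reorder at two scales, and we look for pairs that become non-crossing as a result.

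To find such pairs, we view the optimal solution as a drawing of a multigraph on the cells, in which a typical edge crosses at most about $r$ others. A crossing number argument then shows that we lose a factor of about $\sqrt r$. We can therefore select about $\min\{r,\mathsf{OPT}/\sqrt r\}$ pairs, and we take $r\approx\mathsf{OPT}^{2/3}$.

To route them, we first write down a highly congested non-crossing routing, encoded by words in a free group. We then spread it out using an explicit Lipschitz map into the Cayley tree of the group.

Several ideas come from earlier work. Selecting the pairs first, and then reordering at several scales, follows the grid algorithms of [CK15, CKN18b]. The free group encoding is due to Schrijver [Sch94]. Our dual tree is built in the manner of [AKPW95]. The duality between stretch and congestion of planar spanning trees appears in [AF09], and hierarchies in which every ball meets few clusters appear in [BCF+23]. We use well-linked separators in the spirit of Räcke [Räc02].

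**Organization.** Section 2 contains preliminaries. Sections 3 and 4 reduce Theorems 1.1 and 1.2 to a selection theorem and a routing theorem, which are proved in Sections 5 and 6. Section 7 proves Theorem 1.3, and Section 8 lists open problems. The Appendix contains three standard proofs and a table of parameters.

## 2 Preliminaries

We allow pairs with $s_i=t_i$, which are routed by a single vertex. Two disjoint subsets of a linear order *interleave* if there are elements $a<b<a'<b'$ with $a,a'$ in one of them and $b,b'$ in the other.

**Well-Linked Sets.** A *vertex cut* is a partition $(A,C,B)$ of the vertices with no edge between $A$ and $B$. A set $Z$ is *well-linked* if every vertex cut satisfies
$$\min\{|A\cap Z|,|B\cap Z|\}+|C\cap Z|\le\alpha|C|.\tag{1}$$
Here $\alpha$ is the constant approximation factor of the algorithm of [AKR03] for sparsest vertex cut in planar graphs (see [CKL16, Section 2]). That algorithm either certifies that $Z$ is well-linked, or finds a cut for which the left side of (1) exceeds $|C|$. By the planar separator theorem, a well-linked set in a planar graph has $O(\sqrt n)$ vertices.

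**Random Partitions.** Given a connected graph, let every vertex $u$ draw an independent exponential variable $\xi_u$ with mean $\gamma$. Assign each vertex $v$ to the *part* of the vertex $u$ that maximizes $\xi_u-d(u,v)$.

**Lemma 2.1** ([MPX13, MPVX15])**.** *Every part induces a connected graph of radius at most $\max_u\xi_u$. A fixed ball of radius $a$ meets more than $i$ parts with probability at most $(1-e^{-2a/\gamma})^i$.*

**Touching Arcs.** The following is a form of the Fox–Pach bound for touching strings (see [EGL16]).

**Lemma 2.2.** *Suppose we are given $m$ disjoint simple arcs on the sphere, and a family of disjoint closed discs, each meeting at most $c\ge2$ arcs. Then we can efficiently find $\Omega(m/c)$ arcs, no two of which meet a common disc.*

**Free Groups.** We write $|u|$ for the reduced length of an element $u$ of a free group.

**Observation 2.3.** *Given group elements $b_1,\dots,b_z$ and a target order on their indices, we can compute $k_1,\dots,k_z$ such that, for every $a$, the product $\prod_{i\le a}k_ib_ik_i^{-1}$ equals the product of $b_1,\dots,b_a$ in the target order. Each $k_a^{-1}$ is a product of some of $b_1,\dots,b_{a-1}$, without repetition.*

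**Proof.** If inserting $b_a$ changes the ordered product from $UV$ to $Ub_aV$, let $k_a=V^{-1}$. ∎

## 3 Algorithm Setup

A set $O$ of demand pairs is *anchored at $Z$* if there are node-disjoint connected subgraphs $Q_i$, one for each $(s_i,t_i)\in O$, such that $Q_i$ contains $s_i$, $t_i$ and a vertex of $Z$. Let $\Lambda(x)=2^{\sqrt{\log x\log\log n}}\log n$. Our main technical result is the following.

**Theorem 3.1.** *There is an efficient algorithm that receives a 3-connected planar graph $G_0$ with at most $n$ vertices, a well-linked set $Z$, a set of demand pairs and an integer $\kappa$. If some set of $\kappa$ pairs is anchored at $Z$, then with constant probability it routes $\kappa^{2/3}/\Lambda(\kappa)^{O(1)}$ pairs by node-disjoint paths.*

### 3.1 Proof of Theorems 1.1 and 1.2

For $U\subseteq V(G)$, the *torso* of $U$ is obtained from $G[U]$ by turning the neighborhood of each component of $G\setminus U$ into a clique. The next lemma is proved in the Appendix.

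**Lemma 3.2.** *Given a connected planar graph $G$, we can efficiently compute sets $Z\subseteq U\subseteq V(G)$ such that:*

- *every component of $G\setminus Z$ has at most $|V(G)|/2$ vertices;*
- *every component of $G\setminus U$ has at most two neighbors; and*
- *the torso $G_0$ of $U$ is 3-connected or has at most three vertices, and $Z$ is well-linked in $G_0$.*

We may assume that $G$ is connected. Let $\kappa_0$ be the number of paths in an optimal solution that meet $Z$. Then $\kappa_0\le K:=\min\{\mathsf{OPT},O(\sqrt n)\}$.

Contract each component of $G\setminus U$ into a random one of its neighbors. This gives the graph $G_0$, and we move the terminals accordingly. Every routing in $G_0$ lifts to $G$.

Conversely, for each of the $\kappa_0$ paths $P$, the set $V(P)\cap U$ is connected in $G_0$. With probability at least $1/4$ it contains the images of both ends of $P$. So with constant probability, at least $\kappa_0/8$ pairs are anchored at $Z$ in $G_0$. We apply Theorem 3.1 for every $\kappa$, and repeat the experiment $O(\log n)$ times. If $|U|\le3$, we route a single pair instead. With high probability, this routes $\kappa_0/\eta$ pairs, where $\eta=O(K^{1/3}\Lambda(K)^{O(1)})$.

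We also solve the problem recursively in the components of $G\setminus Z$, take the union of these solutions, and return the better of the two routings. Every optimal path meets $Z$ or lies in one of the components. Hence each level of the recursion adds at most $\eta$ to the approximation factor, which is $O(\eta\log n)$ in total.

The bound $K=O(\sqrt n)$ gives Theorem 1.1. The bound $K\le\mathsf{OPT}$, together with $\sqrt{xy}\le\epsilon x+y/\epsilon$, gives Theorem 1.2. ∎

### 3.2 Parameters and the Auxiliary Graph

We turn to Theorem 3.1. For the analysis, fix an anchored set $O$ of $\kappa$ pairs, so $|Z|\ge\kappa$. If half of them have $s_i=t_i$, we just route pairs of this kind. So, halving $\kappa$, we may assume that all pairs have distinct ends.

Let $\tau=\lceil c\log n\rceil$ for a large constant $c$, and let
$$\gamma=\tau^{\,2+\lceil\sqrt{\log\kappa/\log\tau}\,\rceil}=\Lambda(\kappa)^{O(1)}.$$
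We can afford to lose any fixed power of $\gamma$. In particular we assume that $\kappa\ge\gamma^{30}$, as otherwise one path suffices. Let $L$ be the largest integer with $\gamma^L\le\kappa^{2/3}$. Then $20\le L\le\tau$ and $\tau^{L+2}\le\gamma$.

Every 3-connected planar graph has a spanning tree of maximum degree at most 3 [Bar66]. The algorithm of [FR94] comes within 1 of the optimal degree, so it finds a spanning tree $T_0$ of $G_0$ with degrees at most 4. We build a plane multigraph $H$ as follows.

1. Draw a small circle, the *ring* of $v$, around each vertex $v$ of $G_0$. Its intersections with the edges at $v$ become new vertices, and its arcs become edges.
2. Each edge of $G_0$ now consists of a *middle edge* and two *stubs* inside the rings. For edges not in $T_0$, delete the stubs.
3. For edges of $T_0$, replace the middle edge and both stubs by $\gamma^5$ parallel copies each.

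The *gadget* of $v$ consists of $v$, its stubs and its ring. Every cut of $H$ that separates two vertices of $G_0$ has at least $\gamma^5$ edges. Replacing vertices by their gadgets, we regard the graphs $Q_i$ as disjoint connected subgraphs of $H$. Let $\delta(A)$ denote the set of edges of $H$ leaving $A$.

**Observation 3.3.** *Every $A\subseteq V(H)$ satisfies $\min\{|A\cap Z|,|Z\setminus A|\}\le2\alpha|\delta(A)|$.*

**Proof.** Let $C$ be the set of vertices of $G_0$ whose gadgets contain an end of an edge of $\delta(A)$, so $|C|\le2|\delta(A)|$. Each other gadget lies inside $A$ or outside $A$. This defines a vertex cut of $G_0$, to which we apply (1). ∎

A cut is *short* if it has at most $\gamma^{L+2}$ edges. By Observation 3.3, exactly one side of a short cut contains at most $|Z|/10$ vertices of $Z$. We call it the *small side*.

## 4 Clusters, Cells, and Good Terminals

Let $D$ be the dual of $H$. We identify each edge with its dual, so the cycles of $D$ are cuts of $H$.

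### 4.1 Constructing Clusters

Let $D_0=D$. For $j=1,\dots,L$, partition $D_{j-1}$ as in Lemma 2.1, and contract the parts to obtain the unweighted graph $D_j$. A *$j$-cluster* is a set of vertices of $D$ forming one vertex of $D_j$. With high probability, the following hold for all $j$:

- each part of $D_{j-1}$ has a BFS tree whose paths have at most $\tau\gamma$ vertices;
- each ball of radius $\gamma$ in $D_{j-1}$ meets at most $\tau$ parts.

We assume this from now on. A connected subgraph with at most $a\gamma$ vertices, for an integer $a$, is covered by $a$ such balls (follow an Euler tour of a spanning tree). So it meets at most $a\tau$ parts.

Extend the union of all the BFS trees to a spanning tree $T^*$ of $D$. Every cluster induces a subtree of $T^*$. Induction on the levels gives two properties.

**(C1)** For $i\le j$, a path of $T^*$ inside a $j$-cluster meets at most $(\tau\gamma)^{j-i}$ $i$-clusters. In particular, it has at most $\gamma^{j+1}$ vertices.

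**(C2)** For $i\le\min\{b,L\}$, a path of $D$ with at most $\gamma^b$ vertices meets at most $\tau^i\gamma^{b-i}$ $i$-clusters.

The edges outside $T^*$ form a spanning tree $T$ of $H$. Root it at a vertex $\rho$ such that, for every $e\in T$, the set $T_e$ of vertices below $e$ contains at most $|Z|/2$ vertices of $Z$. The cut $\delta(T_e)$ is the fundamental cycle of $e$ with respect to $T^*$.

### 4.2 Cells and Pendants

Let $S_j$ be the set of edges joining distinct $j$-clusters. Let $K_j$ be the component of $(V(H),S_j)$ containing $\rho$. Then $H=K_0\supseteq K_1\supseteq\dots\supseteq K_L$. We use the following terms.

- The *rank* of an edge is the largest $j$ for which it lies in $K_j$.
- A *$j$-pendant* is a set $T_e$, where $e\in T\setminus K_j$ has its upper end in $K_j$.
- A *$j$-cell* is the set of all faces of $H$ contained in one face of $K_j$.

**Lemma 4.1.** *The following hold for $1\le j\le L$.*

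1. *$T\cap K_j$ is a spanning tree of $K_j$. Hence the $j$-pendants partition $V(H)\setminus V(K_j)$, and for every $e\in T\setminus K_j$, the set $T_e$ lies in a $j$-pendant.*
2. *A $j$-pendant meets at most $\gamma^{j+2}/3$ of the graphs $Q_i$.*
3. *A $j$-cell induces a subtree of $T^*$. Each path of this subtree shares edges with at most $\gamma^{j+2}$ of the graphs $Q_i$.*

**Proof.** (1) Let $e\in S_j\setminus T$. Both components of $T^*-e$ are unions of $j$-clusters. So the fundamental cut of $e$ in $T^*$ lies in $S_j$. This cut is the fundamental cycle of $e$ in $T$.

(2) If $T_e$ is a $j$-pendant, then $e\notin S_j$, and so $|\delta(T_e)|\le\gamma^{j+1}$ by (C1). A graph $Q_i$ meeting $T_e$ contains an edge of $\delta(T_e)$ or a vertex of $T_e\cap Z$. By Observation 3.3, there are at most $(1+2\alpha)\gamma^{j+1}$ such graphs.

(3) The cells are the components of $D\setminus E(K_j)$. For $e\in T\setminus K_j$, the fundamental cycle $\delta(T_e)$ avoids $K_j$ by (1). Hence the cells are connected in $T^*$.

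Fix a cell, and walk along the boundary of the corresponding face of the connected graph $K_j$. The edges that leave this boundary into the face are not in $S_j$. So all faces of the cell that touch $K_j$ lie in one $j$-cluster $Y$.

Any other face $x$ of the cell has a vertex in some $j$-pendant $T_e$. The dual cycle $\delta(T_e)$ lies in $Y$, and $x$ lies on this cycle or on the same side of it as $T_e$. Therefore the $T^*$-path from $x$ to $Y$ uses only edges whose ends in $H$ belong to $T_e$. Every $T^*$-path in the cell is covered by two such paths and one path inside $Y$. The claim follows from (2) and (C1). ∎

**The tour.** Let $\Gamma$ be the boundary of a thin neighborhood of $T$, traversed starting next to $\rho$. It runs twice along each edge of $T$, and it crosses each edge of $T^*$ twice. The faces it visits form an Euler tour of $T^*$.

For each terminal, fix one point where $\Gamma$ passes next to it, and identify the terminal with this point. This gives the *tour order* on the terminals, and places each terminal in one $j$-cell for each $j$. The terminals of a pendant are consecutive in this order. Distinct $j$-cells do not interleave, because they are disjoint subtrees of $T^*$.

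### 4.3 Good Terminals

For each vertex $x$ of $D$, fix a BFS tree of $D$ rooted at $x$. An *$x$-loop* is the closed walk formed by one edge and the tree paths from its ends to $x$. It contains at most one cycle.

A terminal $t$ is *bad* if, for some $3\le j\le L$ and some face $x$ incident with an edge of $K_j$, there is an $x$-loop of length at most $\gamma^{j-2}$ whose cycle has $t$ on its small side. Otherwise $t$ is *good*. This can be tested efficiently.

**Lemma 4.2.** *Each terminal is bad with probability at most $1/100$.*

**Proof.** Fix $t$ and $j$. Among the cycles of $D$ of length at most $\gamma^{j-2}$ with $t$ on the small side, choose a cycle $C$ whose small side $A$ is inclusion-maximal. If there is none, then level $j$ cannot make $t$ bad. The choice of $C$ does not depend on the clustering.

Let $B$ be the ball of radius $2\gamma^{j-2}+1$ around a vertex of $C$. By (C2), its image in $D_{j-1}$ lies in a ball of radius $\tau^{j-1}$. By Lemma 2.1, the next partition splits it with probability at most $2\tau^{j-1}/\gamma\le2/\tau^3$. So it is enough to show that level $j$ does not make $t$ bad when $B$ lies in one $j$-cluster.

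We first show that $\rho\notin A$. Let $e_1,\dots,e_\ell$ be the edges of $C$ in order. Let $U_a=T_{e_1}\triangle\cdots\triangle T_{e_a}$, where $T_e=\emptyset$ for $e\notin T$. Modulo 2, the cut $\delta(U_a)$ is the walk $e_1,\dots,e_a$ plus the $T^*$-path between its ends. By (C1) it is short, and so is each $\delta(T_{e_a})$.

Thus each $T_{e_a}$ has at most $|Z|/10$ vertices of $Z$. If the same holds for $U_{a-1}$, then $U_a$ has at most $|Z|/5$, so it is the small side of its cut. By induction $U_\ell=A$, and no $U_a$ contains $\rho$.

Since $C$ has no edge of $S_j$, it follows that $K_j$ is disjoint from $A$. Now let $x$ be incident with an edge $e$ of $K_j$, and consider an $x$-loop of length at most $\gamma^{j-2}$. The loop cannot meet $C$, since both faces of $e$ would then lie in $B$. Hence it lies strictly on the side of $C$ opposite to $A$. If its cycle had $t$ on the small side, that side would properly contain $A$, contradicting the choice of $C$. ∎

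We discard all pairs with a bad terminal. With constant probability, at least $\kappa/2$ pairs of $O$ remain.

### 4.4 Sortable Sets

**Definition.** A set $I$ of demand pairs with $2|I|$ distinct good terminals is *sortable* if it comes with a level $8\le j\le L$, and a partition of its terminals into *fixed blocks* and *free blocks*, such that the following hold.

**(P1)** $|I|\le\gamma^{L-8}$. For $1\le i\le L$, each $i$-pendant contains terminals of at most $\max\{1,\gamma^{i-9}\}$ pairs of $I$.

**(P2)** Each block has at most $\gamma^{j-8}$ terminals. It lies in one $L$-cell, and it is consecutive, in tour order, among the terminals of $I$ in that cell.

**(P3)** A $j$-cell that meets a free block meets no other block.

**(P4)** We are given a list of the terminals in which no two demand pairs interleave, of the following form. The $L$-cells appear one after another, in some order. Within an $L$-cell, the blocks appear in tour order. A fixed block is listed in tour order. In a free block, the $j$-cells appear one after another in some order, each listed in tour order.

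**Theorem 4.3.** *There is an efficient algorithm that, with constant probability, finds a sortable set of $\kappa^{2/3}/\gamma^{O(1)}$ pairs.*

**Theorem 4.4.** *Given a sortable set $I$, we can efficiently route $\Omega(|I|/\gamma^5)$ of its pairs by node-disjoint paths in $G_0$.*

These two theorems together imply Theorem 3.1. We prove them in the next two sections.

## 5 Selecting the Demand Pairs

A *level-$j$ layout* is a family of disjoint, pairwise non-interleaving sets of terminals, called *groups*. Each group lies in one $j$-cell, and is designated as a source group or a destination group. A pair *belongs* to the layout if its source is in a source group and its destination is in a destination group. An *interval* of a group is a set of its terminals that are consecutive within the group.

A *box* $J\times J'$ consists of an interval $J$ of a source group and an interval $J'$ of a destination group. It contains the pairs $(s,t)$ with $s\in J$ and $t\in J'$.

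A *chain* is a sequence of boxes $J_a\times J'_a$ on the same two groups, with $J_1<J_2<\cdots$ and $J'_1>J'_2>\cdots$, such that no $j$-pendant meets two of the $J_a$ or two of the $J'_a$.

Let $r_j=2\gamma^{j+2}$.

### 5.1 The Structure of the Anchored Set

**Lemma 5.1.** *Suppose that the pairs of $O'\subseteq O$ belong to a level-$j$ layout. Consider the multigraph whose vertices are the groups and whose edges are the pairs of $O'$. There is a drawing of it on the sphere, and a directed conflict graph on $O'$ with out-degrees at most $r_j$, such that:*

- *the edges leave each vertex in the tour order of their terminals, with the same orientation at all vertices; and*
- *two edges that are not adjacent in the conflict graph meet only at common endpoints.*

**Proof.** The side of $\Gamma$ not containing $T$ is a disc, which $H$ meets in disjoint chords, one for each edge of $T^*$. Make the disc round and the chords straight. The convex hulls of the groups are disjoint.

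Place the vertex of each group inside the disc, very close to its first terminal. Join it by a straight segment to each terminal of $O'$ in the group, and extend the segment from $\Gamma$ to the actual vertex of $H$. These *tails* meet only at the group vertices, and they leave these vertices in tour order. A tail crosses exactly the edges of a $T^*$-path in one $j$-cell.

Draw the edge $(s_i,t_i)$ along its two tails and a path in $Q_i$, erasing any loops. Add an arc from pair $i$ to pair $i'\ne i$ if a tail of $i$ meets $Q_{i'}$. Lemma 4.1(3) bounds the out-degrees. ∎

**Lemma 5.2.** *Suppose that $m\ge1$ given pairs of $O$ belong to a level-$j$ layout, and let $r=r_j$. Possibly after exchanging the roles of sources and destinations, there are integers $N,h,\mu\ge1$ and $N$ chains of $h$ boxes each, such that:*

- *each box contains at least $\mu$ of the given pairs;*
- *the chains use distinct destination groups, and their source sides lie in disjoint intervals of source groups; and*
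- *$\mu\le110r$ and $Nh\sqrt\mu\ge m/(\gamma^2\sqrt r)$.*

**Proof.** Let $\lambda=2(\log n+1)$. The *degree* of a group is the number of given pairs with a terminal in it.

*Step 1: a matching.* Classify the pairs by the smaller degree of their two groups, and by the side that attains it. After possibly exchanging the roles, there is an integer $d$ such that at least $m/\lambda$ pairs have destination degree in $[d,2d)$ and source degree at least $d$. Keep only these pairs and their groups. At most $m/d$ groups remain on each side.

Cut each source group into as few intervals as possible with at most $d$ kept pairs each. This gives a new layout with $\nu\le3m/d$ groups.

A *bundle* is the set of kept pairs joining two groups of the new layout. For some integer $b$, the bundles with size in $[b,2b)$ contain at least $m/\lambda^2$ pairs. Keep only these bundles, and let $E\ge m/(2\lambda^2b)$ be their number. Each group is in at most $2d/b$ of them. So there is a matching consisting of
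$$N\ge\frac{Eb}{4d}\ge\frac{m}{8\lambda^2d}\tag{2}$$
bundles.

*Step 2: bounding $d$.* We follow the probabilistic proof of the crossing lemma. Apply Lemma 5.1 to the new layout. Choose a random representative from each bundle, and retain each group independently with probability $p=\min\{1,\sqrt{b/(4r)}\}$.

There are at most $2bEr$ conflicts. So the expected number of conflicts between two retained representatives with four distinct ends is at most $2p^4Er/b\le p^2E/2$. Delete one edge from each such conflict. In the remaining simple graph no two independent edges cross, so it is planar by the Hanani–Tutte theorem. Hence $p^2E/2\le3p\nu$, which gives $m/d\ge pE/18$. Substituting into (2),
$$N\ge\frac{pm}{288\lambda^4b}\ge\frac{pm}{\gamma b}.$$

If $b\le110r$, each matched bundle gives a chain with one box. We take $h=1$ and $\mu=b$, and obtain $N\sqrt\mu\ge m/(11\gamma\sqrt r)$.

*Step 3: large bundles.* Assume that $b>110r$, so $p=1$, and fix a matched bundle. Some pair $e_0$ in it conflicts with at most $2r$ others in it. Discard $e_0$ and these pairs. Divide the rest into four classes, according to whether the source precedes that of $e_0$, and whether the destination precedes that of $e_0$. Keep the largest class, which has at least $b/5$ pairs.

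Two non-conflicting pairs of the class, together with $e_0$, form three internally disjoint curves between two points. These curves have opposite cyclic orders at the two points. So the sources of the two pairs appear in the order opposite to that of their destinations.

Number the class once by increasing source and once by decreasing destination. The two numbers of a pair differ by at most its number of conflicts in the class, which averages at most $2r$. So for at least $b/10$ pairs they differ by at most $4r$.

Cut these pairs, in source order, into consecutive sets of size $r$, and keep every eleventh set. This gives at least $h=\lfloor b/(110r)\rfloor$ sets. From one kept set to the next, the source numbers increase by more than $10r$, and so the destination numbers increase by more than $2r$. A $j$-pendant is an interval of the tour that meets fewer than $r$ pairs of $O$. Hence the minimal boxes containing the kept sets form a chain. With $\mu=r$ we get $Nh\sqrt\mu\ge m/(220\gamma\sqrt r)$. ∎

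### 5.2 Finding Arrangements

An *arrangement* for a layout is a sequence $I_1,\dots,I_z$ of sets of pairs belonging to it, called *pieces*, with two properties.

- The sources of each piece lie in one group, and so do its destinations.
- The groups can be listed one after another, each in tour order, so that the sources appear piece by piece in the order $I_1,\dots,I_z$, and the destinations appear in the order $I_z,\dots,I_1$.

In particular, distinct pieces share no terminals. The definition is symmetric in sources and destinations, and it is preserved when pairs are deleted.

A set of pairs is *$c$-sparse* if, for all $1\le i\le L$, each $i$-pendant contains terminals of at most $c\gamma^{i+2}$ of its pairs.

**Lemma 5.3.** *Fix a level-$j$ layout, with $8\le j\le L$, and an integer-valued function $\phi$ with $1\le\phi(\mu)\le\mu$. Let $\mathcal A$ be an efficient algorithm that receives a box and a set $\mathcal N'$ of pairs in it, and returns a $c$-sparse subset of $\mathcal N'$, of size at least $\phi(\mu)$ whenever $|\mathcal N'\cap O|\ge\mu/2$.*

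*Then, given a set $\mathcal N$ of pairs belonging to the layout, we can efficiently find an arrangement whose pieces are subsets of outputs of $\mathcal A$. Its union $I\subseteq\mathcal N$ is $(2c+1)$-sparse, and*
$$\gamma^{j-8}\ \ge\ |I|\ \ge\ \min\left\{\gamma^{j-8},\ \frac{|\mathcal N\cap O|}{\gamma^3\sqrt{r_j}}\cdot\min_{1\le\mu\le110r_j}\frac{\phi(\mu)}{\sqrt\mu}\right\}.$$

**Proof.** We try both choices of roles and all $h,q\le n$, and return the best result. Order the sources by concatenating the source groups arbitrarily, and start with $I=\emptyset$.

For $i\le j$, an $i$-pendant is *saturated* if it contains terminals of at least $\gamma^{i+2}$ pairs of $I$. A pair of $\mathcal N$ is *available* if it has no terminal in a saturated pendant. A box is *rich* if $\mathcal A$, applied to its available pairs, returns at least $q$ pairs.

In each iteration, we consider the chains of $\lceil h/2\rceil$ rich boxes whose destination group is unused, and whose source intervals come after those of all chains chosen so far. We choose one whose last source interval ends first. This is a path computation in an acyclic graph on the boxes, since the conditions on a chain need only be checked for consecutive boxes. From each of its boxes we add to $I$, as a new piece, $q$ of the pairs returned by $\mathcal A$. When no such chain exists, we truncate $I$ to at most $\gamma^{j-8}$ pairs and stop.

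The result is an arrangement. For $i\le j$, an $i$-pendant meets at most two pieces of any one chain, and it receives no pairs once it is saturated. This gives $(2c+1)$-sparsity at these levels. At higher levels it follows from the truncation.

For the lower bound, apply Lemma 5.2 to $\mathcal N\cap O$. Consider the run with the corresponding roles, the corresponding $h$, and $q=\phi(\mu)$. Designate $\mu$ pairs of $\mathcal N\cap O$ in each box of the $N$ chains. Suppose that the run has $u$ iterations, so $|I|\le uh\mu$ before truncation.

At most $2|I|/\gamma^{i+2}$ $i$-pendants are saturated. By Lemma 4.1(2), at most $2L|I|$ pairs of $O$ ever become unavailable. So at most $8Lu$ of the $N$ chains lose more than a quarter of their designated pairs. At most $u$ of them have their destination group used.

Each remaining chain has $\lceil h/2\rceil$ boxes that stay rich throughout the run. By induction, the $a$th chosen chain ends no later than the $a$th remaining chain. Hence at most $u$ chains remain, and $N\le(8L+2)u$. Before truncation we thus have $|I|\ge uhq/2\ge Nh\phi(\mu)/\gamma$, and the bound follows from Lemma 5.2. ∎

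### 5.3 Completing the Proof of Theorem 4.3

We apply Lemma 5.3 twice, and then clean up the result.

**Step 1: the inner level.** Suppose we are given a box $J\times J'$ of any layout, and a set $\mathcal N'$ of pairs in it. Let $m=|\mathcal N'\cap O|$. For each $8\le j\le L$, the intersections of $J$ and of $J'$ with the $j$-cells form a level-$j$ layout. Apply Lemma 5.3 to it, with the algorithm that returns a single pair, so $c=1$ and $\phi=1$. We obtain a 3-sparse arrangement of singletons, of size at most $\gamma^{j-8}$ and at least $\min\{\gamma^{j-8},m/\gamma^{j+6}\}$.

If $m\ge\gamma^{16}$, the level with $\gamma^j\le\sqrt m<\gamma^{j+1}$ gives at least $\sqrt m/\gamma^9$ pairs. Otherwise a single pair, viewed as an arrangement of level 8, achieves this bound. Let $\mathcal A$ return the best of these results. It satisfies the hypothesis of Lemma 5.3 with $c=3$ and $\phi(\mu)=\lceil\sqrt\mu/\gamma^{10}\rceil$.

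**Step 2: the outer level.** We build $O(\log n)$ level-$L$ layouts. In each of them we rename the two ends of a pair if this makes the pair belong to the layout.

In the first layout, the groups are the $L$-cells, each designated at random as a source or a destination group. A pair with ends in different $L$-cells belongs to it with probability $1/2$.

For the other layouts, number the terminals $0,1,2,\dots$ in tour order. For each $a$, cut the tour into consecutive intervals of $2^{a+1}$ terminals. For each such interval and each $L$-cell, the terminals of the cell in the first half form a source group, and those in the second half form its *sibling* destination group. Here we only use pairs that join siblings. Every pair with both ends in one $L$-cell joins siblings for some $a$.

So with constant probability, one of the layouts contains at least $\kappa/\gamma$ of the remaining pairs of $O$. Apply Lemma 5.3 to each layout, with the algorithm of Step 1. Since $\sqrt{r_L}\le2\gamma\kappa^{1/3}$ and $\gamma^{L+1}>\kappa^{2/3}$, the best result is a 7-sparse arrangement with at least $\kappa^{2/3}/\gamma^{16}$ and at most $\gamma^{L-8}$ pairs.

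Each of its pieces carries an inner arrangement of singletons at some level. Losing a factor of $L$, we keep only pieces with one common level $j$. The sources of a piece form a block, and so do its destinations. Then (P2) holds.

List the terminals according to the outer arrangement and, within blocks, according to the inner arrangements. For the first layout, put all source groups first; then all pairs are nested. For the other layouts, list the groups of each $L$-cell in tour order; then the pairs joining two siblings are nested, and they occupy an interval of their own. In both cases no two pairs interleave.

**Step 3: ensuring (P3).** Assume first that at least half of the pairs have both ends in one $j$-cell. Keep only these pairs, and declare all blocks fixed. For (P4), we must check that two pairs of one piece do not interleave in tour order. If they lie in the same $j$-cell, this follows from the inner arrangement. Otherwise it holds because $j$-cells do not interleave.

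In the remaining case, keep the pairs whose ends lie in different $j$-cells. The blocks of an $L$-cell are linearly ordered. A terminal has type *first* if its block is the first one meeting its $j$-cell. Otherwise it has type *last* if its block is the last such block, and type *middle* if not. All middle terminals of a block lie in a single $j$-cell. Indeed, two cells that each have terminals before, inside and after the block would interleave.

Keep the most common of the nine combinations of source type and destination type. Next, designate each $j$-cell at random for sources or for destinations. Keep the pairs that agree with these designations, which is a quarter of them in expectation.

A block of middle terminals now lies in one $j$-cell. It is therefore already listed in tour order, and we declare it fixed. We declare all other blocks free. A $j$-cell meeting a free block contains terminals of only one type, first or last, so it meets only one block. Thus (P3) and (P4) hold.

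**Step 4: ensuring (P1).** Let $I'$ be the current set, and choose a maximal subset $I\subseteq I'$ satisfying (P1). Each pair of $I'\setminus I$ has a terminal in a pendant whose bound is tight. At most $2|I|/\max\{1,\gamma^{i-9}\}$ $i$-pendants are tight, and each of them meets at most $7\gamma^{i+2}$ pairs of $I'$. So $|I'|\le(1+14L\gamma^{11})|I|$. Properties (P2)–(P4) survive deletions, so $I$ is sortable. ∎

## 6 Routing a Sortable Set

In this section we prove Theorem 4.4. From now on, "terminal" refers to a terminal of $I$.

Consider the free group with one generator $g_i$ for each $(s_i,t_i)\in I$. A *labeling* $w$ assigns a group element to each oriented edge of $D$, with inverse elements for opposite orientations. The *word* of a walk is the product of its labels. A labeling is *valid* if the word of the dual walk around a vertex $v$ of $H$ is conjugate to $g_i^{\pm1}$ when $v\in\{s_i,t_i\}$, and is trivial when $v$ is not a terminal.

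For a valid labeling, a cycle of $D$ that has no terminal on one of its sides has a trivial word. Indeed, this word is a product of conjugates of the words around the vertices on that side.

### 6.1 Constructing a Basic Labeling

**Lemma 6.1.** *We can efficiently find a valid labeling in which every edge $e$ of rank $a$ has $|w(e)|\le\gamma^{a-7}$ if $e\in T^*$, and $|w(e)|\le2+\gamma^{a-7}$ if $e\in T$.*

**Proof.** Give $s_i$ the letter $g_i$ and $t_i$ the letter $g_i^{-1}$. The product of the letters in the list of (P4) is trivial. Let $q=\gamma^{j-8}$.

*Conjugators.* The terminals of a free block that lie in one $j$-cell form a *chunk*. Each terminal of a fixed block is a chunk by itself. The word of a chunk is the product of its letters in tour order. A chunk or an $L$-cell is *complete* once the tour has passed all of its terminals.

For each free block, apply Observation 2.3 to the words of its chunks, indexed in order of completion, with the target order from (P4). By (P3), this assigns a single element $k_X$ to each $j$-cell $X$ meeting the block. For all other $j$-cells let $k_X=1$. The *value* of a chunk in $X$ with word $b$ is $k_Xbk_X^{-1}$.

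For an $L$-cell $F$, let $b_F$ be the product of the values of its chunks, in order of completion. By (P2), this is the product of its letters in the order of (P4). Apply Observation 2.3 to the elements $b_F$, indexed in order of completion, with the target order from (P4). This gives elements $k_F$. For $L$-cells without terminals let $k_F=1$.

*A potential along the tour.* At a time $\theta$ when the tour is in the $L$-cell $F$ and in the $j$-cell $X\subseteq F$, let
$$P(\theta)=\Sigma\cdot k_F\cdot\Sigma_F\cdot k_X\cdot\pi_X.$$
The three factors that depend on $\theta$ are the following products, each taken in chronological order:

- $\Sigma$ is the product of $k_{F'}b_{F'}k_{F'}^{-1}$ over the complete $L$-cells $F'$;
- $\Sigma_F$ is the product of the values of the complete chunks of $F$, except that it is reset to 1 when $F$ becomes complete;
- $\pi_X$ is the product of the letters of $X$ passed so far whose chunk is not yet complete.

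Completing a chunk or an $L$-cell only regroups these factors. So passing a terminal multiplies $P$ on the right by its letter. At the end of the tour $\Sigma=1$, and $P$ returns to its initial value.

Consider an edge of $T^*$ that the tour first crosses from $X\subseteq F$ to $X'\subseteq F'$. This crossing multiplies $P$ on the right by
$$\begin{cases}1&\text{if }X=X',\\ (k_X\pi_X)^{-1}k_{X'}&\text{if }X\ne X'\text{ and }F=F',\\ (k_F\Sigma_Fk_X\pi_X)^{-1}k_{F'}k_{X'}&\text{if }F\ne F'.\end{cases}$$
We take this element as the label of the edge. If $X\ne X'$, then between the two crossings the tour passes all terminals of $X'$ and none of $X$, since cells are subtrees of $T^*$. The same holds for $F\neq F'$. Hence the second crossing multiplies $P$ by the inverse of the label.

If the tour runs along an edge $e\in T$ at times $\theta<\theta'$, in faces $x$ and $x'$, we give $e$ the label $P(\theta)^{-1}P(\theta')$ from $x$ to $x'$.

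Now go around a vertex $v$ in the direction of the tour. The labels telescope to 1, provided that we insert the letter of $v$ at its position when $v$ is a terminal. So the labeling is valid.

*Lengths.* Each of the five factors of $P$ has length at most $2|I|$. So every label has length at most $20\gamma^{L-8}$, which settles rank $L$.

An edge of $T^*$ of rank $a<j$ has a trivial label. If $j\le a<L$, its label has length at most $3q\le\gamma^{a-7}$.

Finally, let $e\in T$ have rank $a<L$. Then $T_e$ lies in an $(a+1)$-pendant, so by (P1) it contains $m_e\le2\max\{1,\gamma^{a-8}\}$ terminals. Between times $\theta$ and $\theta'$ the tour stays in one $(a+1)$-cell. If $a<j$, the label is simply the product of these $m_e$ letters.

If $a\ge j$, the label has the form $(k_X\pi_X)^{-1}Yk_{X'}\pi_{X'}$, where $Y$ is the product of the values of the chunks completed between $\theta$ and $\theta'$. A block contained in $T_e$ contributes one letter per terminal to $Y$. At most two other blocks meet $T_e$, and by Observation 2.3 each contributes at most $2q$ letters. So the label has length at most $m_e+8q\le\gamma^{a-7}$. ∎

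### 6.2 Smoothing the Labeling

Let $d$ denote distance in $D$. Let $\sigma(x)$ be the minimum of $\gamma^{L-2}$ and the length of a shortest closed walk through $x$ with a non-trivial word. The word of a closed walk of length $\ell$ at $x$ is the product of the words of the $x$-loops of its edges, and each of these loops has length at most $\ell$. So $\sigma(x)$ is determined by the $x$-loops, and it can be computed efficiently. It has three properties.

**(S1)** $|\sigma(x)-\sigma(y)|\le2d(x,y)$.

**(S2)** $\sigma(x)\ge\gamma^5$. This is because a shorter cycle does not separate any two terminals.

**(S3)** If $x$ is incident with an edge of rank $a$, then $\sigma(x)\ge\gamma^{a-2}$. This is because all terminals are good.

When $d(x,y)\le\sigma(x)/10$, all shortest paths from $x$ to $y$ have the same word, which we denote by $w(x,y)$.

**Claim 6.2.** *If $d(x,y)\le\sigma(x)/10$, then $|w(x,y)|\le\sigma(x)/200$.*

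**Proof.** Write $\sigma=\sigma(x)$, and let $R$ be a shortest path from $x$ to $y$. Each vertex $z$ of $R$ has $0.8\sigma\le\sigma(z)\le1.2\sigma$. By (S2), (S3) and Lemma 6.1, each label on $R$ has length at most $2+1.2\sigma/\gamma^5\le4\sigma/\gamma^5$.

Choose $i$ with $\gamma^{i+2}\le\sigma<\gamma^{i+3}$. By (C2), $R$ meets at most $\tau^i\gamma^3\le\gamma^4$ $i$-clusters. Traverse $R$ in rounds. In each round, advance to the last vertex of $R$ in the current $i$-cluster, and then take the next edge, if there is one. There are at most $\gamma^4$ rounds.

The first part of a round has the same word as the $T^*$-path between its ends. Indeed, the two form a closed walk of length at most $\sigma/10+\gamma^{i+1}<0.8\sigma$. By (C1), this $T^*$-path has at most $(\tau\gamma)^{i-a}$ edges of rank $a$ for each $a<i$, and none of higher rank. So its word has length at most $L\tau^i\gamma^{i-7}\le\sigma/\gamma^5$. Altogether, $|w(x,y)|\le5\sigma/\gamma$. ∎

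**Lemma 6.3.** *We can efficiently find a valid labeling $w'$ in which all labels have length at most 1, and the edges incident with any one face of $H$ use at most one generator.*

**Proof.** View the Cayley tree of the free group as a continuous metric tree, with unit-length edges and metric $\Delta$. The group acts on it by isometries. In the spirit of McShane's formula for Lipschitz extensions, we define for each vertex $x$ of $D$ the following function on this tree:
$$\Phi_x(z)=\max_{y:\ d(x,y)\le\sigma(x)/10}\Big(\Delta(z,w(x,y))-\tfrac14d(x,y)\Big).$$

The maximum of two functions $\Delta(\cdot,u_1)+c_1$ and $\Delta(\cdot,u_2)+c_2$ is again a function of this form. Indeed, either one of them dominates the other, or they take a common value $c$ at some point $u$ of the segment $[u_1,u_2]$. In the latter case, every point reaches $u_1$ or $u_2$ through $u$, so the maximum is $\Delta(\cdot,u)+c$. Therefore
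$$\Phi_x(z)=\Delta(z,f(x))+c_x$$
for a point $f(x)$ and a number $c_x$ that we can compute.

Let $e$ be an edge from $x$ to $x'$. By Claim 6.2, a term of $\Phi_x$ with $d(x,y)>\sigma(x)/50$ is dominated by the term with $y=x$. If $d(x,y)\le\sigma(x)/50$, then (S1) and (S2) give $d(x',y)\le\sigma(x')/10$. Moreover $w(x,y)=w(e)w(x',y)$, since the corresponding closed walk is shorter than $\sigma(x)$. Using this in both directions, we get
$$\big|\Phi_x(z)-\Phi_{x'}(w(e)^{-1}z)\big|\le\tfrac14\quad\text{for all }z.$$
Evaluating at $z=f(x)$ and at $z=w(e)f(x')$ gives
$$\Delta\big(f(x),w(e)f(x')\big)\le\tfrac14.\tag{3}$$

Let $h(x)$ be a group element closest to $f(x)$, and set $w'(e)=h(x)^{-1}w(e)h(x')$. This only conjugates the words of closed walks, so $w'$ is valid. By (3), $|w'(e)|=\Delta(h(x),w(e)h(x'))\le5/4$, and hence $|w'(e)|\le1$.

If $w'(e)\ne1$, then the midpoint of the tree edge from $h(x)$ to $h(x)w'(e)$ lies on the segment between $f(x)$ and $w(e)f(x')$. So it is within distance $1/4$ of $f(x)$. At most one midpoint is this close to $f(x)$. Therefore all non-trivial labels leaving $x$ are equal. ∎

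### 6.3 Completing the Proof of Theorem 4.4

At each vertex of $H$, cyclically reduce the word of $w'$ around it. The cancellations give a non-crossing matching of the incident edges with non-trivial labels, and matched edges carry the same generator. At a non-terminal, no such edge is left unmatched. At $s_i$ and at $t_i$, exactly one is left, and it carries $g_i$. Following the matchings gives a trail from $s_i$ to $t_i$ for each pair of $I$. After a small perturbation near the vertices, these trails become disjoint simple arcs.

Fix a vertex $v$ of $G_0$. At most $4\gamma^5$ faces of $H$ lie inside its ring, and every stub and ring edge of $v$ borders one of them. By Lemma 6.3, at most $4\gamma^5$ trails use these edges. Any other trail that touches the gadget of $v$ uses one of the at most $4\gamma^5$ copies of middle edges of $T_0$ at $v$. So at most $8\gamma^5$ trails touch the gadget.

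Apply Lemma 2.2 to the discs bounded by the rings, slightly enlarged. We obtain $\Omega(|I|/\gamma^5)$ trails, no two of which touch a common gadget. They project to node-disjoint walks in $G_0$ that connect their demand pairs. This proves Theorem 4.4, and with it Theorem 3.1. ∎

## 7 Proof of Theorem 1.3

In D$k$S, we are given an $N$-vertex graph and an integer $k\ge2$, and we seek $k$ vertices spanning the most edges. Our reduction takes the passage from routings to drawings and separators from [CKN18a]. It takes the idea of randomly inflating the instance from [CDGT23], though our inflation has polynomial size.

The *density* of a graph is its number of edges divided by its number of vertices. We assume that $N$ is large, and we write $\beta$ for $\beta(N^{c})$, with $c$ a large constant.

**Claim 7.1.** *Suppose that some $k$ vertices span at least $h\ge1$ edges. Then, with constant probability, we can efficiently find a subgraph with $O(h)$ edges and density at least $\delta=h/(200k\beta)$.*

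We first deduce the theorem. Guess the optimal value $h^*$, let $h=\lceil h^*/2\rceil$, and start with $Y=\emptyset$. While $|Y|<k$ and $Y$ spans fewer than $h^*/2$ edges, apply the claim to the graph without the edges spanned by $Y$, and add the vertices found to $Y$.

Each step adds $O(k\beta)$ vertices, and $Y$ always spans at least $\delta|Y|$ edges. If $|Y|<k$ at the end, then $Y$ spans at least $h^*/2$ edges. Otherwise $k\le|Y|=O(k\beta)$, and a random $k$-subset of $Y$ spans $\Omega(\delta k^2/|Y|)=\Omega(h^*/\beta^2)$ edges in expectation.

**Proof of Claim 7.1.** Take $M=N^{100}$ copies of the graph and $W=10Mk$ *zones*. Assign every vertex of every copy to an independent, uniformly random zone. For each edge of each copy, create a demand pair with one new terminal in the zone of each of its ends.

We use a grid with rows $-30Mh,\dots,30Mh$. Each zone is an interval of columns, and consecutive zones are $100Mh$ columns apart. The terminals of a zone lie on row 0, at distance $10h$ from each other and from the ends of the zone. In each zone, we delete the vertical edges between rows $-5h$ and $-5h-1$. This creates a long face, the *slit* of the zone. The instance has size $N^{O(1)}$.

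*A large routing exists.* In every copy, mark the $k$ vertices and $h$ of the edges they span. A marked vertex shares its zone with another marked vertex with probability at most $1/10$. So with probability at least $1/2$, there are at least $Mh/2$ marked edges both of whose ends avoid this. We route all of them.

Draw $Mh$ disjoint *lanes* from left to right, with lane $(a,i)$ for the $i$th marked edge of copy $a$. Lanes that are at least two rows apart can all move up or down together, by one row per column.

Suppose that a zone has exactly one marked vertex, from copy $a_0$. Then lane $(a,i)$ enters and leaves the zone on row $20h(a-a_0)+2i$. The lanes with $a\ne a_0$ go straight. The lanes of copy $a_0$ move together within rows $-2h,\dots,2h$, so that each passes through its own terminal if that terminal is in the zone.

In all other zones the lanes go straight, and between zones they move together as needed. No deleted edge is used, so $\mathsf{OPT}\ge Mh/2$.

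*From a routing to a dense subgraph.* The approximation algorithm routes $m\ge Mh/(2\beta)$ pairs, and we may assume that $m\le Mh$. Split the routed terminals of each zone into as few consecutive sets of size at most $h$ as possible. The routed pairs form a multigraph on these sets, whose number is at most $W+2m/h\le2W$.

Place each vertex of this multigraph in the slit of its zone. Join it to its terminals by disjoint curves that cross $5h$ grid edges each. Together with the routing, this gives a drawing in which any $e$ edges have at most $10he$ crossings among themselves.

We use the following theorem of Gazit and Miller [GM90]. Consider a planar graph with vertex weights, none exceeding $2/3$ of the total. Then we can efficiently split it into two parts, each with at most $2/3$ of the total weight, by deleting $O(\sqrt{\sum_v\deg(v)^2})$ edges.

We turn the crossings into vertices of weight 0, and weight the other vertices by their degrees. The theorem then splits any subgraph with $e\ge h$ edges into parts with at most $2e/3$ edges each, at a cost of $O(\sqrt{he})$ edges. Repeat until all parts have at most $c_1h$ edges. The total cost is $O(m/\sqrt{c_1})\le m/2$ for a large constant $c_1$. So some part has $e\le c_1h$ edges and density at least $m/(4W)\ge h/(80k\beta)$. If its edges touch $z$ zones, then $e/z\ge h/(80k\beta)$.

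*Returning to the original graph.* Consider the bipartite multigraph on copies and zones that has one edge for each vertex of each copy. The probability that some $x\le N^3$ of its nodes span more than $1.1x$ edges is at most
$$\sum_{1\le x\le N^3}(2W)^x\,(x^2N/W)^{1.1x}=o(1).$$
Assume that this does not happen. Suppose that our $e$ edges come from $y$ copies and have $v$ distinct ends in these copies. Then $y\le v/2$ and $y+z\le3e\le N^3$. Hence $v\le1.1(y+z)$, which gives $v\le2.5z$. So in some copy, our edges form a subgraph of density at least $e/v\ge\delta$. ∎

## 8 Conclusion and Open Problems

We have shown that NDP-Planar can be approximated within a factor of $n^{1/6+o(1)}$, and that a polynomial factor is necessary if it is necessary for D$k$S. We have not determined the optimal exponent, and we do not claim that it is $1/6$. The polynomial loss in our algorithm comes from balancing the factor $\sqrt r$ of Lemma 5.2 against the capacity $r$ of the top level. By Theorem 1.3, removing this loss altogether would require progress on D$k$S. It would also be interesting to derandomize the algorithm, and to extend it to edge-disjoint paths in planar graphs, where paths may cross and Lemma 5.1 no longer applies.

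## A Proofs Omitted from Sections 2 and 3

**Proof of Lemma 2.1.** If $v$ is assigned to $u$, then so is every vertex on a shortest path from $v$ to $u$, and $d(u,v)\le\xi_u$. This gives the first claim.

If the part of $u$ meets the ball of radius $a$ around $x$, then $\xi_u-d(u,x)$ is within $2a$ of the largest such value. Condition on the $(i+1)$st largest value, and on which $i$ vertices exceed it. By memorylessness, each of them independently exceeds it by at most $2a$ with probability at most $1-e^{-2a/\gamma}$. ∎

**Proof of Lemma 2.2.** We use Clarkson–Shor sampling. Let $E$ be the number of pairs of arcs that meet a common disc. Sample each arc with probability $1/c$. In every disc met by exactly two sampled arcs, join these two by a curve inside the disc that is otherwise disjoint from them. Contracting the sampled arcs gives a planar graph. Hence $E\cdot c^{-2}(1-1/c)^{c-2}\le3m/c$, and so $E=O(cm)$. The greedy algorithm then finds an independent set of $\Omega(m/c)$ arcs. ∎

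**Proof of Lemma 3.2.** Call a set *balanced* if deleting it from $G$ leaves components with at most $|V(G)|/2$ vertices. Every vertex cut $(A,C,B)$ of a torso extends to a vertex cut $(A^+,C,B^+)$ of $G$, since the neighborhood of each outside component is a clique of the torso. We always name the sides so that $|A^+|\le|V(G)|/2$.

Start with $U=V(G)$. While the torso has a cut with $|C|\le2$ and $A,B\ne\emptyset$, replace $U$ by $B\cup C$. The new components of $G\setminus U$ lie in $A^+$ and have all their neighbors in $C$. So $U$ stays balanced, and all outside components have at most two neighbors. At the end, the torso $G_0$ is 3-connected or has at most three vertices. It is a minor of $G$, and so it is planar.

Next, start with $Z=U$. While the algorithm of [AKR03] finds a cut of $G_0$ for which the left side of (1) exceeds $|C|$, replace $Z$ by $(Z\cap B)\cup C$. This decreases $|Z|$. Each new component of $G\setminus Z$ lies in $A^+$ or in an old component, so $Z$ stays balanced. When the process stops, $Z$ is well-linked in $G_0$. ∎

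## B Table of Parameters

| Parameter | Value | Meaning |
|---|---|---|
| $\kappa$ | at most $\min\{\mathsf{OPT},O(\sqrt n)\}$ | number of anchored pairs |
| $\tau$ | $\Theta(\log n)$ | loss in one round of clustering |
| $\gamma$ | $\Lambda(\kappa)^{O(1)}$, at least $\tau^{L+2}$ | ratio between consecutive scales |
| $L$ | $\lfloor\log_\gamma\kappa^{2/3}\rfloor$ | top level |
| $r_j$ | $2\gamma^{j+2}$ | out-degree bound for conflicts at level $j$ |
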